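# The Springer correspondence for finite Coxeter groups with arbitrary real parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W$ be a finite Coxeter group and $\mathbb H$ a graded Hecke algebra of $W$ with real parameters. We prove that restriction to $W$ matches the irreducible tempered $\mathbb H$-modules of real central character with the irreducible representations of $W$, unitriangularly. The associated graded modules form a Kostka system, so the Lusztig–Shoji algorithm computes their characters. The proof is uniform and uses no sheaves and no classification. In type $H_4$ we deduce the classification of tempered modules and the Polishchuk–Van den Bergh conjecture. The same method shows that every affine Hecke algebra with positive parameters, equal or not, is geometrically equivalent to the group algebra of its extended affine Weyl group.

## 1. Introduction

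### 1.1. Setting

Let $E$ be a Euclidean space and $R\subset E^*$ a reduced root system, not necessarily crystallographic or spanning. Let $W$ be its reflection group, $R^+$ a positive system, and $C\subset E$ the open dominant chamber. Let $c:R\to\mathbb R$ be any $W$-invariant function.

Put $S=\mathbb C[E][r]$, graded by total degree. The graded Hecke algebra $\mathbf H=\bigoplus_{w\in W}S\,t_w$ contains $S$ and $\mathbb CW$ as subalgebras, with
$$t_sf-s(f)t_s=rc_\alpha\,\frac{f-s(f)}{\alpha}\qquad(f\in S,\ s=s_\alpha\text{ simple}).$$
A subscript $a\in\mathbb C$ denotes specialization at $r=a$. We write $\mathbb H=\mathbf H_1$ and $A=\mathbf H_0=\mathbb C[E]\rtimes W$.

A finite-dimensional $\mathbb H$-module is *tempered* if $(\operatorname{Re}\mu,p)\le0$ for all its weights $\mu\in E_{\mathbb C}$ and all $p\in C$. Let $\mathrm{Temp}$ be the set of classes of simple tempered modules with real central character.

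### 1.2. Previous results

For Weyl groups with equal parameters, the work of Springer and Kazhdan–Lusztig [KL] shows that restriction from $\mathrm{Temp}$ to $W$ is unitriangular; see Barbasch–Moy [BM]. The resulting bijection is the Springer correspondence. The same holds for the parameters arising from cuspidal local systems (Lusztig [L2]; see [Ci]). In these cases Kato [Ka] interpreted the Green functions of Shoji and Lusztig homologically, as *Kostka systems*.

Other parameters and groups have been treated one family at a time.

- In types $B$ and $C$, Slooten [Sl] conjectured such a theory for real parameters. It was developed by Ciubotaru–Kato [CK] and Kato [Ka].
- The dihedral groups and $H_3$ were studied by direct calculation [KR, AA, Kr].
- In type $F_4$, Antor [An] constructed an exotic Springer correspondence, which classifies certain modules with unequal parameters.

The best general result is due to Solleveld [So1]: for crystallographic $R$, the restrictions form a basis of the rational representation ring of $W$. He asked there whether unitriangularity holds in general, and Ciubotaru [Ci] expected such a correspondence for arbitrary parameters.

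For $H_4$, Chan and Huang [CH] classified the discrete series. They predicted a Springer correspondence, computable by a Lusztig–Shoji algorithm. They also predicted that the remaining irreducible tempered modules are full induced modules.

### 1.3. Results

**Theorem A.** For every $W$ and every real $c$ there is a unique bijection $\operatorname{Irr}W\to\mathrm{Temp}$, $\sigma\mapsto M_\sigma$, with the following property. If $W\chi_\sigma$ denotes the central character of $M_\sigma$, then $\sigma$ occurs once in $M_\sigma|_W$, and every other constituent $\tau$ satisfies $|\chi_\tau|>|\chi_\sigma|$.

Write $\sigma\sim\tau$ if $W\chi_\sigma=W\chi_\tau$. Filter $M_\sigma$ by the subspaces $\mathbb C[E]_{\le k}\,\sigma$, and let $K_\sigma$ be the associated graded $A$-module. Let $K_{\sigma\tau}(q)\in\mathbb N[q]$ be the graded multiplicity of $\tau$ in $K_\sigma$. Let $*$ be the duality given by the anti-involution of $A$ that fixes $\mathbb C[E]$ and inverts elements of $W$.

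**Theorem B.**

1. $K_\sigma$ is the largest graded quotient of $\mathbb C[E]\otimes\sigma$ whose constituents $\tau$ of positive degree all satisfy $|\chi_\tau|>|\chi_\sigma|$.
2. If $\sigma\not\sim\tau$, then $\operatorname{Ext}^\bullet_A(K_\sigma,K_\tau^*)=0$. If also $|\chi_\sigma|\le|\chi_\tau|$, then $\operatorname{Ext}^\bullet_A(K_\sigma,K_\tau)=0$.
3. Put $\Omega_{\rho\tau}=|W|^{-1}\sum_w\rho(w)\tau(w)/\det(1-qw)$. Then $\Omega={}^tK\Lambda K$ for a matrix $\Lambda$ that is block diagonal with respect to $\sim$.

Thus $(K_\sigma)$ is a Kostka system. Equation (3) is the Lusztig–Shoji equation, and it determines $K$ once the $\chi_\sigma$ are known. Proposition 5.2 computes the $\chi_\sigma$ by finite linear algebra.

To our knowledge Theorems A and B are new for $H_4$ and for $F_4$ with general real parameters, and no uniform proof was available before.

**Theorem C.** Let $W$ be of type $H_4$ and $c\ne0$.

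1. Every module induced from a discrete series of a parabolic subalgebra, twisted by an imaginary character, is irreducible. These are all the irreducible tempered modules.
2. The equivariant derived category $D^b_W(E_{\mathbb C})$ has a semiorthogonal decomposition with pieces $D^b(E_{\mathbb C}^g/Z_W(g))$, one for each conjugacy class of $W$.

Part (2) is the case $H_4$ of Conjecture A of Polishchuk–Van den Bergh [PV]. Among real reflection groups, they proved types $A,B,G_2,F_4$, and Ishii–Nimura [IN] proved rank at most three.

**Theorem D.** The affine Hecke algebra of any root datum $(X,R,Y,R^\vee)$, with any positive parameters, is geometrically equivalent to $\mathbb C[X\rtimes W]$ in the sense of Aubert–Baum–Plymen [ABP].

For equal parameters this follows from Lusztig's asymptotic algebra [BN]. For unequal parameters it is stated as an open question in [ABPS]. Solleveld [So2] proved an analogue for Schwartz algebras. Lusztig's construction needs his conjectures P1–P15, which are known only in special cases (see [DP]). We construct a substitute for the asymptotic algebra. We do not identify it with Lusztig's ring or prove P1–P15.

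### 1.4. Method

We enlarge $\mathbf H$ to an algebra $\mathbf B$ with one idempotent for each cell of the arrangement $\{\alpha=0\},\{\alpha=c_\alpha\}$. Ordering the cells by distance from the origin filters $\mathbf B$ by ideals. The algebras governing the layers of this filtration do not depend on $r$, and $\mathbf B$ is Morita equivalent to $\mathbf H$. Comparing $r=0$ with $r=1$ gives the theorems.

Several ingredients have precedents. Divisibility descriptions of Hecke algebras are due to Ginzburg–Kapranov–Vasserot [GKV]. Algebras of paths in hyperplane arrangements appear in Webster's work [We]. Stratification by nearest points goes back to Langlands, Kempf, Hesselink and Kirwan. Our layers resemble the semicuspidal algebras of [KM]. The modules $U_x$ of §4 are modelled on Tymoczko's action on the cohomology of Hessenberg varieties.

## 2. The algebra of cells

Let $R'=\{\alpha\in R:c_\alpha\ne0\}$. Each $\alpha\in R'$ defines

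- a *mirror* $\{\alpha=0\}$, with label $d_\alpha=\alpha$;
- a *wall* $\{\alpha=c_\alpha\}$, with label $\ell_\alpha=\alpha-rc_\alpha$.

Wall labels are coprime to mirror labels. "Hyperplane" will mean mirror or wall. A *cell* is a component of the complement of the hyperplanes. For cells $x,y$ put
$$\phi(y,x)=\prod_{\alpha(x)<c_\alpha<\alpha(y)}\ell_\alpha,\qquad d(y,x)=\prod_{\alpha(x)<0<\alpha(y)}d_\alpha\qquad(\alpha\in R'),$$
and let $m(y,x)$ be the number of mirrors separating $x$ from $y$. These data are $W$-equivariant, and $\phi(z,x)$ divides $\phi(z,y)\phi(y,x)$.

Let $\mathbb F=\operatorname{Frac}S$ and $S'=S[d_\alpha^{-1}:\alpha\in R']$. Let $N\subset\mathbb F\rtimes W$ be generated by $S$, $W$ and the operators $\partial_\alpha=d_\alpha^{-1}(1-s_\alpha)$, $\alpha\in R'$. Given $x,y,w$, *lower terms* means an $S'$-combination of elements $u\in W$ with $m(y,ux)<m(y,wx)$. We use the nil-Hecke basis theorem [KK] in the following form.

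**(N)** For any cells $x,y$, the ring $N$ has a left $S$-basis $n_w=d(y,wx)^{-1}w+\text{lower terms}$, indexed by $w\in W$.

Indeed, if $x$ and $y$ lie in one chamber $C'$ of $R'$, then $W=W(R')\rtimes\operatorname{Stab}(C')$, and up to units the basis consists of the usual elements $\partial_u\gamma$. In general, multiply on the right by an element of $W$ that moves $x$ into the chamber of $y$.

Define
$$\mathbf B(y,x)=N\cap\bigoplus_{w\in W}\phi(y,wx)S'w,\qquad \mathbf B=\bigoplus_{x,y}\mathbf B(y,x).$$
The divisibility property gives $\mathbf B(z,y)\mathbf B(y,x)\subset\mathbf B(z,x)$. So $\mathbf B$ is a graded algebra under matrix multiplication. It has idempotents $1_x$ and the central subalgebra $Z=S^W$.

The elements $w\in\mathbf B(wx,x)$ and $w^{-1}\in\mathbf B(x,wx)$ show that $1_x$ and $1_{wx}$ generate the same ideal. Also $\phi(y,x)\in\mathbf B(y,x)$, so
$$\phi(x,y)\phi(y,x)\,1_x\in\mathbf B1_y\mathbf B.\tag{2.1}$$
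The polynomial in (2.1) is the product of the labels of the walls separating $x$ from $y$.

Call $D\in\mathbf B(y,x)$ *$w$-leading* if, up to a unit of $S$,
$$D=\frac{\phi(y,wx)}{d(y,wx)}\,w+\text{lower terms}.$$

**Lemma 2.1.**

(a) Let $D\in\mathbf B(z,y)$ be $v$-leading and $D'\in\mathbf B(y,x)$ be $w$-leading. If no hyperplane separates $vy$ from both $z$ and $vwx$, then $DD'$ is $vw$-leading.

(b) Each $\mathbf B(y,x)$ contains a homogeneous $w$-leading element for every $w$.

(c) Any family $(D_w)_{w\in W}$ of $w$-leading elements is both a left and a right $S$-basis of $\mathbf B(y,x)$.

*Proof.* (a) Along $z,vy,vwx$ the hypothesis makes $\phi$ and $d$ multiplicative and $m$ additive. If $u$ occurs in $D$ and $u'$ in $D'$, then
$$m(z,uu'x)\le m(z,uy)+m(y,u'x)\le m(z,vwx).$$
The second inequality is strict unless $(u,u')=(v,w)$.

(b) The element $w\in\mathbf B(wx,x)$ is $w$-leading. If $x,y$ are adjacent across a wall, then $\phi(y,x)$ is $1$-leading. If they are adjacent across the mirror of $\alpha$, then $y=s_\alpha x$, and $\partial_\alpha\in\mathbf B(y,x)$ is $1$-leading. In general, multiply such elements along a minimal gallery from $wx$ to $y$ and apply (a).

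(c) Write $D\in\mathbf B(y,x)$ as $\sum f_wn_w$. If $m(y,wx)$ is maximal subject to $f_w\neq0$, the coefficient of $w$ in $D$ is $f_w/d(y,wx)$. By coprimality, $\phi(y,wx)$ divides $f_w$. Subtract the corresponding multiples of the $D_w$ and induct. Linear independence follows from triangularity. The right-handed statement follows because $D_wf-w(f)D_w$ consists of lower terms. ∎

In particular $\mathbf B$ is a finite $Z$-module.

## 3. Stratification by distance

### 3.1. Local algebras

For a cell $x$, let $p(x)$ be the point of $\bar x$ nearest to $0$, and put $|x|=|p(x)|$. For $\chi\in E$, let $\mathcal X_\chi$ be the set of cells whose closure contains $\chi$. Two cells of $\mathcal X_\chi$ are separated only by hyperplanes through $\chi$.

For any cell $x$, let $\chi\circ x\in\mathcal X_\chi$ be the cell containing $\chi+\epsilon(p-\chi)$ for $p\in x$ and small $\epsilon>0$. No hyperplane through $\chi$ separates $x$ from $\chi\circ x$. The closure of $\chi\circ x$ contains $\chi+\epsilon(p(x)-\chi)$ for small $\epsilon$. Strict convexity of the ball therefore gives
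$$|x|\le|\chi|\ \text{ and }\ p(x)\ne\chi\quad\Longrightarrow\quad|\chi\circ x|<|\chi|.\tag{3.1}$$

Let $W_\chi$ be the stabilizer of $\chi$. Let $S_\chi\subset S$ be the subalgebra generated by the elements $\xi-r\xi(\chi)$, $\xi\in E^*$. It is graded and $W_\chi$-stable, and $S=S_\chi[r]$. It contains the labels of all hyperplanes through $\chi$. Define
$$\mathbf B_\chi=\bigoplus_{x,y\in\mathcal X_\chi}\mathbf B(y,x)\cap(\mathbb F\rtimes W_\chi),$$
and define $B_\chi$ in the same way with $\operatorname{Frac}S_\chi$ in place of $\mathbb F$.

Let $x,y\in\mathcal X_\chi$ and $v\in W_\chi$. A minimal gallery from $vx$ to $y$ crosses only hyperplanes through $\chi$. So the elements $D_v$ constructed in Lemma 2.1(b) lie in $B_\chi$. They form an $\mathbb F$-basis of $\mathbb F\rtimes W_\chi$ and are part of an $S$-basis of $\mathbf B(y,x)$. Hence they are an $S$-basis of $1_y\mathbf B_\chi1_x$ and an $S_\chi$-basis of $1_yB_\chi1_x$. Therefore
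$$\mathbf B_\chi=B_\chi[r].$$
Let $T_\chi$ be the quotient of $B_\chi$ by the ideal generated by the $1_x$ with $|x|<|\chi|$. It is a graded algebra, possibly zero, and is finite over $S_\chi^{W_\chi}$, which acts centrally.

### 3.2. The filtration

List representatives $\chi_1,\chi_2,\dots$ of the finitely many $W$-orbits of points $p(x)$, in any order of nondecreasing norm. Put
$$T_i=T_{\chi_i},\qquad f_i=\sum_{p(x)=\chi_i}1_x,\qquad\mathbf I_i=\mathbf B(f_1+\dots+f_i)\mathbf B,$$
$$\Delta_i=(\mathbf B/\mathbf I_{i-1})f_i,\qquad\Delta_i'=f_i(\mathbf B/\mathbf I_{i-1}).$$
We have $1_x\in\mathbf I_i$ whenever $p(x)\in W\chi_i$, so the last ideal is $\mathbf B$.

**Theorem 3.1.** Let $\chi=\chi_i$.

(a) $f_i(\mathbf B/\mathbf I_{i-1})f_i=T_i[r]$.

(b) For every cell $y$ there are isomorphisms of right, respectively left, $T_i[r]$-modules
$$1_y\Delta_i\cong\bigoplus_{u\in W/W_\chi}1_{\chi\circ u^{-1}y}T_i[r],\qquad\Delta_i'1_y\cong\bigoplus_{u\in W/W_\chi}T_i[r]1_{\chi\circ u^{-1}y}.$$
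They are graded after shifting the summands. These modules vanish if $|y|\le|\chi|$ and $p(y)\notin W\chi$.

(c) Multiplication $\Delta_i\otimes_{T_i[r]}\Delta_i'\to\mathbf I_i/\mathbf I_{i-1}$ is an isomorphism.

*Proof.* Put $e_\chi=\sum_{x\in\mathcal X_\chi}1_x$. Fix coset representatives $u$, including $1$, and put $y_u=\chi\circ u^{-1}y$. Choose homogeneous $u$-leading elements $D_u\in\mathbf B(y,y_u)$.

Let $x\in\mathcal X_\chi$ and $v\in W_\chi$. The hyperplanes separating $uy_u$ from $y$ miss $u\chi$. Those separating $uy_u$ from $uvx$ contain $u\chi$. So if $D'_v\in1_{y_u}\mathbf B_\chi1_x$ is $v$-leading, then $D_uD_v'$ is $uv$-leading. Lemma 2.1(c) now gives
$$1_y\mathbf Be_\chi=\bigoplus_uD_u\mathbf B_\chi\cong\bigoplus_u1_{y_u}\mathbf B_\chi.$$

Let $\mathfrak k$ be the kernel of $\mathbf B_\chi\to T_i[r]$. It follows that
$$1_y(\mathbf Be_\chi/\mathbf B\mathfrak k)\cong\bigoplus_u1_{y_u}T_i[r].$$
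By (3.1) this vanishes when $|y|\le|\chi|$ and $p(y)\notin W\chi$. Thus $\mathbf I_{i-1}$ kills $\mathbf Be_\chi/\mathbf B\mathfrak k$. On the other hand, $\mathfrak k$ and $e_\chi-f_i$ lie in $\mathbf I_{i-1}$. Hence $\mathbf Be_\chi/\mathbf B\mathfrak k=\Delta_i$. This proves (b) for $\Delta_i$. The proof for $\Delta_i'$ is symmetric, using $u^{-1}$-leading elements of $\mathbf B(y_u,y)$.

If $p(y)=\chi$, then (3.1) kills every summand with $u\ne1$, and we may take $D_1=1_y$. This proves (a).

The map in (c) is surjective. Its kernel is a left submodule killed by $f_i$, by (a), and hence by $\mathbf I_i$. Let $g$ be the product of the labels of the walls that miss $\chi$. Applying (2.1) to $x$ and $\chi\circ x$ gives $g1_x\in\mathbf I_i$ for all $x$. Conjugating gives $w(g)1_x\in\mathbf I_i$ for all $w$ and $x$. So the kernel is killed by the central element
$$z=\sum_{w\in W}w(g)^2.$$
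This element is homogeneous, and its value at $(\chi,1)$ is positive. As a polynomial in $r$ over $S_\chi^{W_\chi}$, it therefore has a nonzero scalar as leading coefficient. Thus $z$ acts injectively on $T_i[r]$. By (b), the tensor product is a direct sum of $Z$-modules $1_xT_i[r]1_{x'}$. Hence the kernel is zero. ∎

The layers $\mathbf I_i/\mathbf I_{i-1}$ are free over $\mathbb C[r]$. So Theorem 3.1 specializes to every $\mathbf B_a$, *with the same algebras $T_i$ for all $a$*. For a $T_i$-module $V$ put
$$\Delta_{i,a}(V)=\Delta_{i,a}\otimes_{T_i}V.$$

**Corollary 3.2.**

(a) If $V$ is simple, then $\Delta_{i,a}(V)$ is finite-dimensional and has a unique simple quotient $L_{i,a}(V)$. We have $f_iL_{i,a}(V)=V$, and all other composition factors are killed by $\mathbf I_i$. The modules $L_{i,a}(V)$ list the simple $\mathbf B_a$-modules without repetition.

(b) For every $T_i$-module $V$ and every $\mathbf B_a$-module $L$ killed by $\mathbf I_{i-1}$,
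$$\operatorname{Ext}^\bullet_{\mathbf B_a}(\Delta_{i,a}(V),L)=\operatorname{Ext}^\bullet_{T_i}(V,f_iL).$$

*Proof.* Part (a) is the standard correspondence between simple modules of an algebra and of a corner algebra, applied to $f_i\in\mathbf B_a/\mathbf I_{i-1,a}$.

For (b), each $\mathbf I_{j,a}/\mathbf I_{j-1,a}$ is an idempotent ideal of $\mathbf B_a/\mathbf I_{j-1,a}$, and it is projective as a left module by Theorem 3.1. Passing to the quotient by such an ideal does not change Ext groups between modules over the quotient. So we may compute over $\mathbf B_a/\mathbf I_{i-1,a}$. There $\Delta_{i,a}(-)$ is exact, preserves projectives, and is left adjoint to $L\mapsto f_iL$. ∎

We say that $L=L_{i,a}(V)$ has *level* $i$. Equivalently, $i$ is the least index with $f_iL\neq0$. Then
$$\min\{|x|:1_xL\ne0\}=|\chi_i|,\tag{3.2}$$
and by Theorem 3.1(b) the minimum is attained only when $p(x)\in W\chi_i$.

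## 4. Morita equivalence with the Hecke algebra

Let $o$ be the cell containing the points deep inside $-C$, and put $e=1_o$.

**Lemma 4.1.** $e\mathbf Be\cong\mathbf H$.

*Proof.* The action on $\mathbf H\otimes_W\mathrm{sgn}=S$ defines a homomorphism $\mathbf H\to\mathbb F\rtimes W$ with
$$t_s\mapsto(\alpha+rc_\alpha)\alpha^{-1}(1-s)-1.$$
If $c_\alpha=0$, this element is $-s$, and $so=o$. Otherwise $\phi(o,so)=-(\alpha+rc_\alpha)$ and $d(o,so)=-\alpha$. In both cases it is an $s$-leading element of $\mathbf B(o,o)$.

The hyperplanes separating $uo$ from $u'o$ are those attached to the roots of $R'$ that separate $uC$ from $u'C$. So Lemma 2.1(a) applies along a reduced word, and the image of $t_w$ is $w$-leading. Lemma 2.1(c) finishes the proof. ∎

In the next lemma a subscript $\mu$ denotes a generalized weight space for $\mathbb C[E]$.

**Lemma 4.2.** Let $L$ be a finite-dimensional $\mathbf B_1$-module, let $\mu\in E_{\mathbb C}$, and put $\lambda=\operatorname{Re}\mu$.

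(a) If no wall through $\lambda$ separates $x$ from $y$, then $(1_xL)_\mu\cong(1_yL)_\mu$.

(b) If $x$ meets $\lambda-wC$, then no wall through $\lambda$ separates $x$ from $wo$. Hence $(1_xL)_\mu\cong(eL)_{w^{-1}\mu}$.

(c) Suppose $L$ is simple with central character $W\mu$. Then $eL\ne0$. Moreover, $eL$ is tempered if and only if $1_xL=0$ whenever $|x|<|\lambda|$.

*Proof.* (a) The elements $\phi(y,x)$ and $\phi(x,y)$ commute with $S$, and their product does not vanish at $\mu$.

(b) The ray from $\lambda$ through a point of $x\cap(\lambda-wC)$ eventually lies in $wo$.

(c) The cones $\lambda-wC$ have dense union, so (b) gives $eL\ne0$. Let $\mathcal O$ be the open ball of radius $|\lambda|$ about $0$. Then $eL$ is tempered exactly when $\operatorname{Re}\mu'-C$ misses $\mathcal O$ for every weight $\mu'$ of $eL$.

If such a cone meets $\mathcal O$, then some cell $x$ meets both. So $|x|<|\lambda|$, and $1_xL\neq0$ by (b). Conversely, suppose $(1_xL)_{\mu'}\ne0$ and $|x|<|\lambda|$. Choose $w$ so that $\operatorname{Re}\mu'-wC$ meets $x\cap\mathcal O$. Then $w^{-1}\mu'$ is a weight of $eL$ whose cone meets $\mathcal O$. ∎

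Put $P_x=\mathbf B(o,x)$, a left $\mathbf H$-module. Let $S_+$ be the ideal of $S$ generated by the elements of positive degree. Then
$$U_x=P_x/S_+P_x$$
is a graded representation of $W$ of dimension $|W|$.

**Theorem 4.3.** We have $P_x\cong\mathbf H\otimes_WU_x$ and $\mathbf Be\mathbf B=\mathbf B$. Thus $L\mapsto eL$ is an equivalence from $\mathbf B_a$-modules to $\mathbf H_a$-modules for every $a$, and
$$1_xL\cong\operatorname{Hom}_W(U_x,eL).\tag{4.1}$$

*Proof. Step 1.* By Lemma 4.2(c), the graded algebra $\mathbf B/\mathbf Be\mathbf B$ vanishes at $r=1$. So it is killed by a power $g_1$ of $r$. By (2.1) it is also killed by the product $g_2$ of all wall labels. The elements $g_1,g_2$ are central, and they are coprime in $S$.

*Step 2.* We show that every $\mathbf H$-linear map $\theta:P_x\to\mathbf H$ is right multiplication by an element of $\mathbf B(x,o)$. After tensoring with $\operatorname{Frac}Z$, both modules become $\mathbb F\rtimes W$. So $\theta$ is right multiplication by some $b\in\mathbb F\rtimes W$.

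For $g=g_1$ or $g_2$, write $g1_x=\sum a_jp_j$ with $a_j\in\mathbf B(x,o)$ and $p_j\in P_x$. Then $gb=\sum a_j\theta(p_j)\in\mathbf B(x,o)$. Since $\mathbf B(x,o)$ is free over the factorial ring $S$, it follows that $b\in\mathbf B(x,o)$.

*Step 3.* Choose a graded $W$-equivariant section $U_x\to P_x$. Since $P_x$ is $S$-free, the induced map $\mathbf H\otimes_WU_x=S\otimes U_x\to P_x$ is an isomorphism by Nakayama's lemma. Hence $P_x$ is projective.

By the dual basis lemma and Step 2, there are $b_j\in\mathbf B(x,o)$ and $p_j\in P_x$ with $p=p\sum b_jp_j$ for all $p\in P_x$. Thus $1_x=\sum b_jp_j\in\mathbf Be\mathbf B$. Finally, $1_xL=\operatorname{Hom}_{\mathbf H}(P_x,eL)$ gives (4.1). ∎

From now on we identify $\mathbf B_a$-modules with $\mathbf H_a$-modules.

## 5. Proofs of Theorems A and B

Call a simple $T_i$-module $V$ *nilpotent* if the elements $\xi-r\xi(\chi_i)$ of $S_{\chi_i}$ act nilpotently on it. For any fixed $a$, this says that $a\chi_i$ is the only weight of $f_iL_{i,a}(V)$.

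The simple $A$-modules with central character $0$ are the irreducible representations of $W$, with $E^*$ acting by zero. So Corollary 3.2 gives a bijection
$$\operatorname{Irr}W\longleftrightarrow\{(i,V):V\text{ a nilpotent simple }T_i\text{-module}\},\qquad\sigma=L_{i,0}(V_\sigma).\tag{5.1}$$

**Lemma 5.1.** Let $L$ be a simple $\mathbb H$-module of level $i$ and central character $W\mu$. Then $L$ is tempered if and only if $|\operatorname{Re}\mu|\le|\chi_i|$. In that case every weight of $f_iL$ has real part $\chi_i$.

*Proof.* The first statement is Lemma 4.2(c) combined with (3.2). Let $p(y)=\chi_i$, and let $\lambda$ be the real part of a weight of $1_yL$. Lemma 4.2(a) gives $1_{\lambda\circ y}L\ne0$. Hence $|\chi_i|\le|\lambda\circ y|\le|\lambda|$. If $L$ is tempered, these are equalities, and (3.1) forces $\lambda=p(y)$. ∎

### Proof of Theorem A

By Lemma 5.1, $L_{i,1}(V)$ lies in $\mathrm{Temp}$ exactly when $V$ is nilpotent. Its central character is then $W\chi_i$. Together with (5.1) this gives a bijection
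$$\sigma\longmapsto M_\sigma=L_{i,1}(V_\sigma),\qquad W\chi_\sigma=W\chi_i.$$

We claim that $M_\sigma=\Delta_{i,1}(V_\sigma)$. Every composition factor of the right side has central character $W\chi_i$ and some level $j\ge i$. By Lemma 5.1 it is tempered and $W\chi_j=W\chi_i$. So $j=i$, and Corollary 3.2(a) proves the claim.

The $\mathbf H$-module $\mathbf M=e\Delta_i\otimes_{T_i}V_\sigma$ is free of finite rank over $\mathbb C[r]$, by Theorem 3.1(b). Hence its fibres $M_\sigma$ and $\Delta_{i,0}(V_\sigma)$ are isomorphic as representations of $W$. The latter has $\sigma$ as a composition factor exactly once. Its other factors have central character $0$ and levels $j>i$. The vanishing statement in Theorem 3.1(b) shows that $|\chi_j|>|\chi_i|$. This is the required triangularity.

For uniqueness, note that in any such bijection $M_\sigma$ is the member of $\mathrm{Temp}$ with the longest central character among those containing $\sigma$. ∎

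**Proposition 5.2.** Among the cells $x$ such that $\sigma$ occurs in $U_x$, choose one with $|x|$ minimal. Then $W\chi_\sigma=Wp(x)$. Moreover, the level of any simple $\mathbb H$-module is the least level of its $W$-constituents.

*Proof.* Apply (4.1) to (3.2) and to the definition of level. ∎

### Proof of Theorem B

The module $V_\sigma$ is a simple module over a finite-dimensional graded quotient of $T_i$, so it admits a grading. This makes $\mathbf M$ graded. Normalize the grading so that the head $\sigma$ of $\mathbf M/r\mathbf M$ lies in degree $0$. Then $\mathbf M=S\sigma$ by Nakayama's lemma. Since $\mathbf M$ has no $r$-torsion, it is the Rees module of our filtration on $M_\sigma$. Therefore
$$K_\sigma=\Delta_{i,0}(V_\sigma).$$

(1) We have just seen that $K_\sigma$ is a quotient of the stated kind. Let $L$ be any graded quotient of $\mathbb C[E]\otimes\sigma$ whose constituents of positive degree have level greater than $i$. Then $L$ is killed by $\mathbf I_{i-1}$ and is generated by $f_iL=V_\sigma$. So it is a quotient of $K_\sigma$.

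(2) Suppose $\sigma\not\sim\tau$ and $|\chi_\sigma|\le|\chi_\tau|$. We may order the $\chi_j$ so that $\tau$ has larger level than $\sigma$. Then $K_\tau$ and $K_\tau^*$ are killed by $\mathbf I_i$, and Corollary 3.2(b) gives both vanishing statements. The remaining case follows from $\operatorname{Ext}^\bullet(K_\sigma,K_\tau^*)\cong\operatorname{Ext}^\bullet(K_\tau,K_\sigma^*)$.

(3) Choose a primitive idempotent $\varepsilon_\tau\in\mathbb CW$ for each $\tau$. Then $\Omega_{\rho\tau}$ is the graded dimension of $\varepsilon_\rho A\varepsilon_\tau$. By Theorem 3.1(c),
$$\Omega_{\rho\tau}=\sum_i\operatorname{gdim}\bigl(\varepsilon_\rho\Delta_{i,0}\otimes_{T_i}\Delta'_{i,0}\varepsilon_\tau\bigr).$$

Up to shift, the graded simple $T_i$-modules are the $V_\sigma$ of level $i$. Let $Q_\sigma$ be the graded projective cover of $V_\sigma$, and $Q'_\sigma$ that of the dual right module $V_\sigma^\vee$. The graded projective module $\varepsilon_\rho\Delta_{i,0}$ contains $Q'_\sigma$ with graded multiplicity
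$$\operatorname{gdim}(\varepsilon_\rho\Delta_{i,0}\otimes_{T_i}V_\sigma)=K_{\sigma\rho}(q).$$

The right $A$-module $V_\sigma^\vee\otimes_{T_i}\Delta'_{i,0}e$ satisfies the right-handed version of (1), by the same proof. Since all representations of $W$ are self-dual, the anti-involution of $A$ identifies it with $K_\sigma$. So $\Delta'_{i,0}\varepsilon_\tau$ contains $Q_\sigma$ with graded multiplicity $K_{\sigma\tau}(q)$. This proves (3), with $\Lambda_{\sigma\sigma'}=\operatorname{gdim}(Q'_\sigma\otimes_{T_i}Q_{\sigma'})$ for $\sigma\sim\sigma'$. ∎

**Example.** Suppose $c>0$ and $\chi_\sigma$ is regular. Then $V_\sigma$ is one-dimensional. Computing the degrees of the elements $D_u$ in Theorem 3.1 gives, up to a power of $q$,
$$\operatorname{gdim}K_\sigma=\sum_{\mu\text{ a weight of }M_\sigma}q^{\#\{\alpha\in R^+\,:\,-c_\alpha<\alpha(\mu)<0\}}.$$
For the $H_4$ discrete series of dimensions $5$ and $14$, the weights listed in [CH] give $4+q$ and $9+4q+q^2$. These agree with the $W$-structures conjectured there.

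## 6. Type $H_4$: proof of Theorem C

Replacing $t_s$ by $-t_s$ if necessary, assume $c>0$. Let $I$ be a set of simple roots, and $\delta$ a discrete series of the corresponding semisimple parabolic subalgebra, with central character $W_I\chi_\delta$. For $\nu\in E_{\mathbb C}^{W_I}$, let $\pi(\delta,\nu)$ be the induced module. Its restriction to $W$ does not depend on $\nu$. It is tempered for imaginary $\nu$. It is irreducible for generic $\nu$, because the relevant intertwining operators are then invertible.

We use the following published results.

**(F1)** $\mathbb H$ has $20$ discrete series, all with real central character [CH]. Up to conjugacy there are $14$ pairs $(I,\delta)$ with $I$ proper [Kr, KR]. The numbers $|\chi_\delta|^2/c^2$, computed in the appendix of [CH] for roots of squared length $2$, are distinct:

| Type of $I$ | Values |
|---|---|
| $\emptyset,\ A_1,\ A_1^2,\ A_2$ | $0,\ \frac12,\ 1,\ 2$ |
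| $I_2(5)$ | $3\pm\sqrt5$ |
| $A_2A_1,\ A_3$ | $\frac52,\ 5$ |
| $I_2(5)A_1$ | $\frac72\pm\sqrt5$ |
| $H_3$ | $8,\ \frac{11}2,\ \frac{31}2\pm6\sqrt5$ |

For $|I|\le2$, $\delta$ is a Steinberg module or the three-dimensional discrete series of $I_2(5)$. In either case it contains the sign representation once.

**(F2)** If $M$ is simple and tempered and $M'$ is a discrete series, then $\operatorname{Ext}^1_{\mathbb H}(M,M')=0$ [Ch, Theorem 1.2]. The same holds with $M,M'$ exchanged, by the weight-preserving duality on $\mathbb H$-modules.

**(F3)** Every simple module $M$ is a subquotient of some $\pi(\delta,\nu)$ such that $\operatorname{Re}\nu\in\bar C$ and $M$ has a weight $\mu$ with $\operatorname{Re}(\mu-\nu)\in W\chi_\delta$. If $M$ is tempered, $\nu$ can be taken imaginary. This combines the Langlands classification [Ev] with the description of tempered modules recalled in [CH, §2].

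**(F4)** A connected graded Noetherian PI algebra of finite global dimension is a domain [SZ].

*Step 1: counting.* For proper $I$, a simple quotient of $\pi(\delta,0)$ has the weights of $\delta$, so it is not a discrete series. By Theorem A,
$$|\mathrm{Temp}|=|\operatorname{Irr}W|=34=20+14.$$
So each of the fourteen central characters $W\chi_\delta$ carries exactly one simple tempered module that is not a discrete series. Call it $M_{\sigma(\delta)}$.

By (F2), a discrete series composition factor of $\pi(\delta,0)$ would split off and be a quotient, which is impossible. So all composition factors equal $M_{\sigma(\delta)}$. Their number $k_\delta$ is the multiplicity of $\sigma(\delta)$ in $\pi(\delta,0)|_W$. If $|I|\le2$, the sign representation occurs once in $\pi(\delta,0)$, so $k_\delta=1$.

*Step 2: splitting the layers.* For $\sigma,\tau$ of level $i$, Corollary 3.2(b) gives
$$\operatorname{Ext}^\bullet_{T_i}(V_\sigma,V_\tau)=\operatorname{Ext}^\bullet_{\mathbb H}(M_\sigma,M_\tau).$$
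By Step 1 and (F2), $\operatorname{Ext}^1$ vanishes if $\sigma\ne\tau$. So $T_i$ is Morita equivalent to the product of the algebras $\Gamma_\sigma=\operatorname{End}(Q_\sigma)^{\mathrm{op}}$. By (F2) again, $\Gamma_\sigma=\mathbb C$ when $M_\sigma$ is a discrete series.

Put $\bar A=A/e\mathbf I_{i-1,0}e$. Then $\Delta_{i,0}(Q_\sigma)$ is the graded projective cover $\bar A\varepsilon_\sigma$ of $\sigma$. Hence $\Gamma_\sigma=\varepsilon_\sigma\bar A\varepsilon_\sigma$ is connected graded. It has finite global dimension, by the displayed equality and the finite global dimension of $\mathbb H$. By (F4) it is a domain.

For a simple $T_i$-module $V$, we also have
$$\dim\operatorname{Hom}(Q_\sigma,V)=[\Delta_{i,0}(V):\sigma]_W=[\Delta_{i,1}(V):\sigma]_W=[L_{i,1}(V):\sigma]_W.$$
The last equality holds because simple modules of level greater than $i$ do not contain $\sigma$. Thus the simple $\Gamma_\sigma$-modules correspond to the simple $\mathbb H$-modules of level $i$ that contain $\sigma$. Their dimensions are the multiplicities of $\sigma$.

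*Step 3: identifying the layers.* Let $M,\delta,\nu,\mu$ be as in (F3), and let $M$ have level $j$. The closure of $\operatorname{Re}\mu-C$ meets $W\chi_\delta$. So Lemma 4.2(b) and (3.2) give $|\chi_j|\le|\chi_\delta|$. The $W$-constituents of $M$ occur in $\pi(\delta,0)$. Theorem A and Proposition 5.2 then force $W\chi_j=W\chi_\delta$.

Now fix a pair $(I,\delta)$ with $I$ proper, and let $\sigma=\sigma(\delta)$ have level $i$. By the last paragraph, the simple modules of level $i$ containing $\sigma$ are subquotients of the $\pi(\delta,\nu)$. Conversely, by Proposition 5.2 every $\pi(\delta,\nu)$ has such a subquotient. So simple $\Gamma_\sigma$-modules have dimension at most $k_\delta$, and the support of $\Gamma_\sigma$ over the centre of $\mathbb H$ has dimension $4-|I|$.

If $|I|\le2$, all simple $\Gamma_\sigma$-modules are one-dimensional. Commutators therefore lie in the Jacobson radical. This radical is nilpotent, hence zero, so $\Gamma_\sigma$ is commutative.

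If $|I|=3$, the division ring of fractions of $\Gamma_\sigma$ is finite over the function field of a complex curve. It is commutative by Tsen's theorem. Taking $\nu$ generic then shows that $k_\delta=1$.

In all cases $k_\delta=1$, and $\Gamma_\sigma$ is commutative, connected graded and regular. So it is a polynomial ring in $4-|I|$ variables.

*Step 4: conclusion.* Since $k_\delta=1$, the module $\pi(\delta,0)$ is irreducible. Let $\nu\neq0$ be imaginary. Every composition factor of $\pi(\delta,\nu)$ has level $i$ by Lemma 5.1. It is not a discrete series, so by Step 2 it contains $\sigma(\delta)$. Hence there is only one factor. With (F3), this proves (1).

By Corollary 3.2(b), the functors $\Delta_{i,0}:D^b(T_i)\to D^b(A)=D^b_W(E_{\mathbb C})$ are fully faithful, with semiorthogonal images. The images generate, by Theorem 3.1(c) and the finite global dimension of $A$. By Steps 2 and 3 we obtain $20,8,4,1,1$ pieces $D^b(\mathbb A^k)$ for $k=0,1,2,3,4$ respectively.

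These are also the numbers of conjugacy classes of elements $g$ with $\dim E^g=k$. Each $E^g_{\mathbb C}/Z_W(g)$ is smooth [PV, Proposition 2.2.6], hence an affine space. This proves (2). ∎

## 7. Affine Hecke algebras

Let $(X,R,Y,R^\vee)$ be a based root datum, and give $E=Y\otimes\mathbb R$ a $W$-invariant inner product. Let $c^+,c^-:R\to\mathbb R$ be $W$-invariant, with $c^-_\alpha=0$ unless $\alpha^\vee\in2Y$.

For each $\alpha$ and each sign $\epsilon$ with $c^\epsilon_\alpha\neq0$, take a wall $\{\alpha=c_\alpha^\epsilon\}$. Two walls may lie on the same hyperplane. Let $R'$ be the set of roots that have a wall, and define mirrors and cells as before.

Let $\Sigma\subset\mathbb R$ be the finitely generated group generated by all $c^\pm_\alpha$ and all $\xi(p(x))$, for $\xi\in X$ and $x$ a cell. Let $\Bbbk=\bigoplus_{\gamma\in\Sigma}\mathbb Cv^\gamma$ be its group algebra. Put $S=\Bbbk[X]$, with $\Bbbk$-basis $(\theta_\xi)_{\xi\in X}$.

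The affine Hecke algebra $\mathcal H=\bigoplus_wSt_w$ is the subalgebra of $\mathbb F\rtimes W$ generated by $S$ and the elements
$$t_s=\frac{(v^{c_\alpha^+}\theta_\alpha-1)(v^{c_\alpha^-}\theta_\alpha+1)}{(\theta_\alpha-1)(\theta_\alpha+1)}\,(1-s)-1\qquad(s=s_\alpha\text{ simple});$$
see [L1]. For a homomorphism $a:\Bbbk\to\mathbb C$, write $\mathcal H_a$ for the specialization. Every positive parameter function arises from suitable $c^\pm$ and $a(v^\gamma)=\exp\gamma$. The specialization $v^\gamma\mapsto1$ is $\mathbb C[X\rtimes W]$.

Recall the following notion [BN, ABP]. A homomorphism $\Phi$ is *spectrum preserving* if, for each primitive ideal $\mathfrak q$ of the target, exactly one primitive ideal of the source contains $\Phi^{-1}(\mathfrak q)$, and this defines a bijection of primitive spectra. It is so *with respect to filtrations* if it respects finite chains of ideals and is spectrum preserving on their layers.

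**Theorem 7.1.** There are a $\mathbb C$-algebra $J$ and a $\Bbbk$-algebra homomorphism $\Phi:\mathcal H\to J\otimes\Bbbk$ with the following properties.

1. For every $a$, the map $\Phi_a$ sends $\mathbb C[X]^W$ into the centre of $J$ and makes $J$ a finite $\mathbb C[X]^W$-module.
2. If $\mathcal H_a$ has finite global dimension, then $\Phi_a:\mathcal H_a\to J$ is spectrum preserving with respect to filtrations.

*Proof.* Use the labels
$$\ell_\alpha^\epsilon=v^{-c^\epsilon_\alpha}\theta_\alpha-\epsilon,\qquad d_\alpha=\prod_{\epsilon\,:\,c_\alpha^\epsilon\ne0}(1-\epsilon\theta_\alpha).$$
Let $\phi(y,x)$ be the product of the wall labels $\ell^\epsilon_\alpha$ with $\alpha(x)<c^\epsilon_\alpha<\alpha(y)$. Define $\mathbf B$ as in §2, without a grading. Each wall label is coprime to every nonzero element of $\mathbb C[X]$ and of $\Bbbk$.

*Bases.* Each $d_\alpha$ equals $1-\theta_\alpha$, $1-\theta_{2\alpha}$ or $1+\theta_\alpha$. In the first two cases $\partial_\alpha$ is a Demazure operator. The third case reduces to the first on twisting by the $W$-invariant character
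$$\xi\mapsto(-1)^{\langle\xi,\eta\rangle},\qquad\eta=\tfrac12\sum_{\beta\in W\alpha\cap R^+}\beta^\vee,$$
which is $-1$ on $W\alpha$ and $1$ on all other roots. So (N) is the basis theorem for the $K$-theoretic nil-Hecke ring [KK]. Lemma 2.1 holds with the same proof. Each $t_s$ is again an $s$-leading element of $\mathbf B(o,o)$, so $\mathcal H=e\mathbf Be$ as in Lemma 4.1.

*Stratification.* For $\chi=\chi_i$, let $S_\chi$ be the $\mathbb C$-span of the elements $v^{-\xi(\chi)}\theta_\xi$. It is $W_\chi$-stable, it contains the labels of the hyperplanes through $\chi$, and $S=S_\chi\otimes\Bbbk$. So §3 applies with $T_i\otimes\Bbbk$ in place of $T_i[r]$. Only the central element $z$ in the proof of Theorem 3.1(c) must be changed.

Give $v^\gamma\theta_\xi$ the degree $\gamma+\xi(\chi)$. This grading is $W_\chi$-invariant, and its degree zero part is $S_\chi$. The top component of $g$ is a monomial, so after multiplying $g$ by a unit we may assume that it is $1$.

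Choose $\xi\in X$ in the same face of the Coxeter fan as $(\chi,\cdot)$. Then $W_\chi$ fixes $\xi$, and $(w\xi)(\chi)<\xi(\chi)$ for $w\notin W_\chi$. For large $n$, the central element
$$z=\sum_{w\in W}w(\theta_{n\xi}\,g)\in\mathbf I_i$$
has top component $|W_\chi|\theta_{n\xi}$, which is a unit. So $z$ acts injectively on $T_i\otimes\Bbbk$. Theorem 3.1 and Corollary 3.2 follow.

*Morita equivalence.* We first find a nonzero $g_1\in\Bbbk$ lying in $\mathbf Be\mathbf B$. Fix a cell $x$. Suppose that the elements $\phi(x,wo)\phi(wo,x)$, $w\in W$, have a common zero $t$ over an algebraic closure of $\operatorname{Frac}\Bbbk$.

Extend the valuation $v^\gamma\mapsto\gamma$ to this field, and define $\lambda\in E$ by $\xi(\lambda)=\operatorname{val}\theta_\xi(t)$. Every wall whose label vanishes at $t$ passes through $\lambda$. If $x$ meets $\lambda-wC$, no such wall separates $x$ from $wo$. This is a contradiction. The Nullstellensatz and (2.1) now provide $g_1$.

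The element $g_1$ is coprime to the product $g_2$ of all wall labels. So Step 2 of Theorem 4.3 gives $\operatorname{Hom}_{\mathcal H}(P_x,\mathcal H)=\mathbf B(x,o)$.

Now suppose that $\mathcal H_a$ has finite global dimension. Let $w_0$ be the longest element of $W$, and define $\kappa:\mathcal H_a\to S_a$ by $\kappa(\sum f_wt_w)=f_{w_0}$. Then $\kappa(hf)=\kappa(h)w_0(f)$ for $f\in S_a$. The matrix $(\kappa(t_ut_w))$ is unitriangular after reindexing by length. So the pairing $\kappa(hh')$ identifies $\mathcal H_a$ with the coinduced module $\operatorname{Hom}_{S_a}(\mathcal H_a,S_a)$. Since $P_{x,a}$ is $S_a$-free,
$$\operatorname{Ext}^j_{\mathcal H_a}(P_{x,a},\mathcal H_a)=\operatorname{Ext}^j_{S_a}(P_{x,a},S_a)=0\qquad(j>0).$$
A finitely generated module of finite projective dimension with this property is projective. So $P_{x,a}$ is projective.

Both $P_x$ and $\mathcal H$ are flat over $\Bbbk$. Hence $\operatorname{Tor}_1^{\mathcal H}(L,P_x)=0$ for every right $\mathcal H_a$-module $L$. So $P_x$ becomes projective after localizing at any maximal ideal $\mathfrak m$ of $Z$ above $a$. The dual basis argument of Theorem 4.3 gives $1_x\in(\mathbf Be\mathbf B)_{\mathfrak m}$. Therefore $\mathbf B_ae\mathbf B_a=\mathbf B_a$.

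*The algebra $J$.* Put
$$F_i=\bigoplus_{u\in W/W_{\chi_i}}1_{\chi_i\circ u^{-1}o}T_i,\qquad J_i=\operatorname{End}_{T_i}(F_i),\qquad J=\prod_iJ_i.$$
Theorem 3.1(b) identifies $e\Delta_i$ with $F_i\otimes\Bbbk$. The left action of $\mathcal H$ on these modules defines $\Phi$. Property (1) holds because $Z_a$ acts centrally on $T_i$ and $T_i$ is finite over it.

The ideal $e\mathbf I_{i,a}e$ kills $e\Delta_{j,a}$ for $j>i$, so it maps into $J_1\times\dots\times J_i$. Assume that $\mathcal H_a$ has finite global dimension. For a simple $T_i$-module $V$, the pullback of $F_i\otimes_{T_i}V$ along $\Phi_a$ is $e\Delta_{i,a}(V)$. This is nonzero by the Morita equivalence. So the $F_i\otimes_{T_i}V$ list the simple $J_i$-modules.

By Corollary 3.2(a), each pullback has exactly one composition factor not killed by $e\mathbf I_{i,a}e$, namely $eL_{i,a}(V)$. These factors list the simple modules of $e\mathbf I_{i,a}e/e\mathbf I_{i-1,a}e$ without repetition. This proves (2). ∎

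### Proof of Theorem D

Affine Hecke algebras with positive parameters have finite global dimension [OS], and this includes $\mathbb C[X\rtimes W]$. So Theorem 7.1 gives homomorphisms
$$\mathcal H_a\longrightarrow J\longleftarrow\mathbb C[X\rtimes W],$$
both spectrum preserving with respect to filtrations.

They induce two $\mathbb C[X]^W$-structures on $J$. By Theorem 7.1(1), these belong to an algebraic family of finite type structures parametrized by the torus $\operatorname{Spec}\Bbbk$. Varying one coordinate at a time joins them by families over $\mathbb C^\times$. Such homomorphisms and such variations are among the moves that define geometric equivalence [ABP]. ∎
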